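\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\Tr}{Tr}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cY{\mathcal Y}
\def\eps{\varepsilon}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\G{\mathbb G}
\def\K{\mathbb K}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\kk{\mathbf k}
\def\fl#1{\lfloor#1\rfloor}

\begin{document}

\title{Rank asymptotics for Kummer families of elliptic curves
over a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an asymptotic formula for the Mordell--Weil rank over
$\F_q(t^{1/d})$ of an elliptic curve with large monodromy, when $d$ divides
$q^n\pm1$. For prime $q$ and $n$ the error term is $O(q^{\eps n})$.
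The main step is to determine the central order of vanishing of the twist by
every primitive character of order at least $q^{\eps n}$. Averaging with
the Riemann hypothesis over finite fields reaches only orders above
$q^{n/2}$. No unproved conjecture is used.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $E$ be a non-isotrivial elliptic curve over $\F_q(t)$, where $q$ is a
power of the prime $p$. Substituting $t^d$ for $t$ gives a family of curves
$E_d$. We write $R(d)$ and $\overline R(d)$ for the ranks of $E_d$ over
$\F_q(t)$ and $\overline\F_q(t)$, and $\ell_q(e)$ for the order of $q$
modulo $e$.

For the curve $y^2+xy=x^3-t$ and $d\mid p^n+1$, Ulmer~\cite{Ulm} proved that
\begin{equation}
\label{eq:Ulmer}
R(d)~=~\sum_{e\mid d}\frac{\varphi(e)}{\ell_q(e)}+O(1).
\end{equation}
Pomerance and Shparlinski~\cite{PS} deduced that the average and typical
ranks in this family are large. They proposed the study of other families,
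such as those of Darmon~\cite{Dar}, hoping for information at least on
analytic ranks. Formula~\eqref{eq:Ulmer} and its relatives~\cite{Ber,CHU}
rest on special geometry: the elliptic surfaces are dominated by products
of curves.

In general the problem is one of non-vanishing. Let $p\nmid e$, let
$\kk=\F_q(\mu_e)$, and let $\chi$ be a faithful character of the Galois
group of $\kk(t^{1/e})/\kk(t)$. For $e>6$, the theorems of Grothendieck and
Deligne give
\begin{equation}
\label{eq:L}
L(E/\kk(t),\chi,s)~=~\prod_{i=1}^N\bigl(1-\alpha_i(\#\kk)^{1-s}\bigr),
\qquad|\alpha_i|=1.
\end{equation}
Here $N$ depends only on $E$. For $p\ge5$ it is the degree of the conductor
of $E$ away from $0$ and $\infty$. Let $\rho(e)$ be the number of $\alpha_i$
equal to $1$, and $\overline\rho(e)$ the number that are roots of unity.
By Galois conjugacy these do not depend on the choice of $\chi$. For
$p\nmid d$, the analytic rank of $E_d$ is
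\begin{equation}
\label{eq:an}
R^{\rm an}(d)~=~\sum_{e\mid d,\ e>6}\rho(e)\frac{\varphi(e)}{\ell_q(e)}+O(1),
\end{equation}
and by Tate~\cite{Tate},
\begin{equation}
\label{eq:Tate}
R(d)\le R^{\rm an}(d),\qquad
\overline R(d)\le\sum_{e\mid d,\ e>6}\overline\rho(e)\varphi(e)+O(1).
\end{equation}

Ulmer~\cite[Section~4]{Ulm2} showed that $\rho(e)\ge1$ if $N$ is odd and
$e\mid q^n+1$. For $d=q^n+1$ this gives analytic rank at least about $d/2n$,
while Brumer's upper bound~\cite{Bru} is about $Nd/2n$. The question is
whether there are any zeros besides the forced ones.

\subsection{Our results}

We put $Q=q^n=p^\nu$ and let $\sigma=\pm1$. A divisor $e$ of $Q-\sigma$ is
called {\it $\eps$-primitive\/} if, for both signs,
$$
\gcd(e,p^j\pm1)~\le~eQ^{-\eps}\qquad(0<j<\nu).
$$
When $\nu$ is prime, every divisor $e\ge2pQ^\eps$ is $\eps$-primitive.

Katz~\cite{Katz} attaches to the family of twists~\eqref{eq:L} a geometric
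monodromy group $G\subset{\rm GL}_N$. We say that $E$ has {\it large
monodromy\/} if $G$ is infinite and contains ${\rm SL}_N$.
Lemma~\ref{lem:large} gives a sufficient condition which can be read off
from the bad fibers. We put $\delta=1$ if $\sigma=-1$ and $N$ is odd, and
$\delta=0$ otherwise.

\begin{theorem}
\label{thm:Vanishing}
Let $E/\F_q(t)$ be non-isotrivial and let $\eps>0$. There is an integer $M$
such that the following holds for each sufficiently large $n$ and each
$\sigma$, as $e$ runs over the $\eps$-primitive divisors of $Q-\sigma$.
\begin{itemize}
\item[(i)] The numbers $\rho(e)$ and $\overline\rho(e)$ depend only on the
largest divisor of $e$ composed of primes not exceeding $M$.
\item[(ii)] If $p\ge5$ and $E$ has large monodromy, then
$\rho(e)=\overline\rho(e)=\delta$.
\end{itemize}
\end{theorem}

Let $P$ be the least prime factor of $\nu$ if $\sigma=1$, and the least odd
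prime factor of $\nu$ if $\sigma=-1$, with $P=\infty$ if there is none.

\begin{theorem}
\label{thm:Rank}
Let $p\ge5$, let $E$ have large monodromy, and let $\eps>0$. For all $n$ and
all $d\mid Q-\sigma$,
$$
R(d)=\delta\,\frac d{2n}+O_{E,\eps}\bigl(Q^{1/P+\eps}\bigr),\qquad
\overline R(d)=\delta\,d+O_{E,\eps}\bigl(Q^{1/P+\eps}\bigr).
$$
The first formula also holds for $R^{\rm an}(d)$.
\end{theorem}

The exponent $1/P$ reflects the contribution of subfields,
and~\eqref{eq:Ulmer} shows that it cannot be lowered in the first formula.
As an example, take
\begin{equation}
\label{eq:example}
y^2+xy~=~x^3-t^d-t^{2d}
\end{equation}
over $\F_p(t)$, with $p\ge5$, $p\ne109$, and let $n$ be prime. The rank is
$d/2n+O(d^\eps)$ for $d=p^n+1$. For $d=p^n-1$ it is $O(d^\eps)$, even over
$\overline\F_p(t)$, although the $L$-function has degree about $3d$.

We also obtain a lower bound for the average Mordell--Weil rank.

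\begin{cor}
\label{cor:Average}
If $p\ge5$, $E$ has large monodromy and $N$ is odd, then for large $x$,
$$
\frac1x\sum_{d\le x}R(d)~\ge~\exp\bigl((\log x)^{1/(2\log\log\log x)}\bigr).
$$
\end{cor}

Proving non-vanishing by averaging over Galois conjugates goes back to
Rohrlich~\cite{Roh}. Over $\Q$, Chinta~\cite{Chi} treated in this way
characters of prime conductor $r$ and order above $r^{7/8+\eps}$. For later
improvements of the exponent in the resulting rank bound, which remains
above $1/2$, see~\cite{DK,Cyc}. In our setting the closest work is Katz's
equidistribution theorem~\cite{Katz}. Its method reaches orders above
$Q^{1/2+\eps}$ and stops there, because Deligne's bounds become trivial.

We pass this barrier $p$-adically. By Dwork's trace formula, an $L$-value is
governed by a product of operators taken along the base $q$ digits of a
fraction $a/e$. We show that the probability of its being $p$-adically very
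small is nearly the same on a small primitive subgroup as on a large one.
The removal of blocks of digits by the Cauchy--Schwarz inequality is modeled
on Spiegelhofer~\cite{Spi}. Proposition~\ref{prop:Gowers} is an analogue, for
products of compact operators, of the decomposition of automatic sequences
due to Byszewski, Konieczny and M\"uller~\cite{BKM}. Its proof compares
dilates of a nilsequence, as in~\cite{FH}. The use of Heegner points in
these families was suggested by Darmon~\cite{Dar}.

Our method needs $\ell_q(e)\ll\log e$. It therefore says nothing about the
rank for a typical $d$, or about the conjecture in~\cite{PS} on the exact
size of the average. We do not compute the implied constants.

\section{Preparations}

\subsection{Notation}

We assume $\eps\le1$ and that $n$ is large. Implied constants may depend on
all data fixed before $n$. For real $x$, $\|x\|$ is the distance to the
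nearest integer. Norms of operators and matrices are $p$-adic, with
$|p|_p=1/p$, and we fix an embedding of $\overline\Q$ in $\overline\Q_p$.
Averages are denoted by $\E$. The {\it $M$-smooth part\/} of an integer is
its largest divisor composed of primes not exceeding $M$.

Let
$$
\cA=\tfrac1{Q-\sigma}\Z/\Z,\qquad
\kk=\F_Q\ \text{ if }\sigma=1,\qquad\kk=\F_{Q^2}\ \text{ if }\sigma=-1.
$$
Then $\kk=\F_q(\mu_e)$ for every $\eps$-primitive $e$. To $\theta\in\cA$ we
attach the character $\chi_\theta=\omega^{(\#\kk-1)\theta}$ of $\kk^\times$,
where $\omega$ is the Teichm\"uller character. It defines a Kummer character
of $\kk(t)$. If $\theta$ has order above $6$, we write $\alpha_i(\theta)$ for
the resulting numbers in~\eqref{eq:L}.

Multiplication by $q$ is invertible on $\cA$. The digit of $\theta$ in
position $i\in\Z$ is $\fl{q\{q^{i-1}\theta\}}$, and $w(\theta)$ is the word
formed by the digits in positions $1,\dots,n$. We identify words with
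integers written in base $q$, and write $|w|$ for the length of $w$. If
$\theta=a/(Q-\sigma)$ with $0<a<Q-\sigma$, then
\begin{equation}
\label{eq:word}
w(\theta)=a\ \text{ if }\sigma=1,\qquad w(\theta)=a-1\ \text{ if }\sigma=-1.
\end{equation}
The expansion of $\theta$ is accordingly $www\cdots$ or
$w\overline ww\overline w\cdots$, where the bar replaces each digit $i$ by
$q-1-i$.

\subsection{Structure of primitive subgroups}

\begin{lemma}
\label{lem:primitive}
Every divisor $e\ge2Q^{1/P+\eps}$ of $Q-\sigma$ is $\eps$-primitive.
\end{lemma}

\begin{proof}
Let $c=\gcd(Q-\sigma,p^j\pm1)$ and $g=\gcd(j,\nu)$. Then
$p^g\equiv\pm1\pmod c$. If $\sigma=-1$ and $\nu/g$ is even, then $c\le2$.
Otherwise $g\le\nu/P$. In both cases $c\le2Q^{1/P}$.
\end{proof}

\begin{lemma}
\label{lem:two}
Put $T=\lceil4/\eps\rceil$ and $\kappa=\eps/4T$. Let $e$ be
$\eps$-primitive. If $uq^s\equiv u'\pmod e$ with $|u|,|u'|\le Q^\kappa$, then
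the same congruence holds modulo $Q-\sigma$.
\end{lemma}

\begin{proof}
Since $e\ge Q^\eps$, we may assume $uu'\ne0$. Dividing by $\gcd(u,u')$, we
may take $u,u'$ coprime, at the cost of replacing $e$ by a divisor
$e_1\ge eQ^{-\kappa}$. By Dirichlet's theorem there are $1\le i\le T$ and
$|t|\le n/T$ with $is\equiv t\pmod n$. Thus $u^iq^t\equiv\pm u'^i\pmod{e_1}$.
After clearing denominators, both sides have size at most
$Q^{\eps/2}<e_1/2$, so they are equal. Hence $u'/u=\pm p^b$ for some
$b\in\Z$, and $q^sp^{-b}\equiv\pm1\pmod{e_1}$.

Write $q^sp^{-b}=Q^cp^j$ with $0\le j<\nu$. Then $e_1$ divides $p^j\pm1$, and
primitivity forces $j=0$. As $e_1>2$, the sign of $u'/u$ is $\sigma^c$, and
the result follows.
\end{proof}

Given an integer $l$, we call $h\in\cA$ {\it negligible\/} on the interval
of positions $(s,t]$ if $\|q^sh\|\le q^{s-t-l}$.

\begin{lemma}
\label{lem:blocks}
There are $K\ge4$ and $0<\lambda_0<1/100K$, depending only on $\eps$, with
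the following property. Let $\cH\subset\cA$ be a subgroup of
$\eps$-primitive order and let $l=\fl{\lambda_0n}$. Then there are integers
$0=t_0<\dots<t_K=n$ with $|t_j-t_{j-1}-n/K|\le n/9K$ for which the intervals
$$
S_j=(t_j-2l,t_j+2l],\qquad I_j=(t_{j-1}-2l,t_j+2l]
$$
satisfy the following, for all $a\in\cA$ and $1\le j,k\le K$.
\begin{itemize}
\item[(i)] Some $h\in\cH$ makes $h-a$ negligible on $I_j$ and $I_k$.
\item[(ii)] Some $h\in\cH$ makes $h-a$ negligible on $I_j$ and on all of
$S_0,\dots,S_K$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e=\#\cH$. The transference theorem~\cite[Section~XI.3]{Cas} says that
the distance from a point $x$ to a lattice of fixed dimension is
$O(\sup\|u\cdot x\|/|u|)$, where $u$ runs over the nonzero vectors of the
dual lattice. Rescaling the coordinates, we obtain the following principle.
If every relation $\sum u_iq^{s_i}\equiv0\pmod e$ with $|u_i|\le X_i$ also
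holds modulo $Q-\sigma$, then for each $a\in\cA$ some $h\in\cH$ satisfies
$\|q^{s_i}(h-a)\|\ll1/X_i$ for all $i$.

Take $K=\lceil3/\kappa\rceil$, $\gamma=1/10K^3$ and $\lambda_0=\gamma/12K$.
The principle and Lemma~\ref{lem:two} give (i) for any admissible $t_j$.

For (ii), put $r_j=\fl{(j-1.1)n/K}$. We choose $t_0,\dots,t_{K-1}$ in turn,
taking $t_i$ among the $K^2$ candidates
$$
\fl{in/K}+b\fl{\gamma n},\qquad0\le b<K^2,
$$
and we put $t_{i+K}=t_i+n$. We require that for each $j$ the congruence
\begin{equation}
\label{eq:many}
uq^{r_j}+\sum_iu_iq^{t_i-2l}\equiv0\pmod e,\qquad
|u|\le Q^{1.4/K},\quad|u_i|\le q^{6l},
\end{equation}
has only the zero solution. Here the sum is over the indices already chosen
with $i\not\equiv j-1,j\pmod K$. This holds at the start, since $e\ge Q^\eps$.

Suppose that $K$ candidates for a new $t_i$ all fail for the same $j$. We get
$K$ relations, each with a nonzero coefficient at its new term. Since
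$q^{6l}\le Q^{\gamma/2K}$, Cramer's rule gives a nontrivial integer
combination which eliminates the earlier $u_i$, and in which all multipliers
and all new coefficients are $O(Q^{\gamma/2})$. The result is
$$
Vq^{r_j}+V'q^{\fl{in/K}-2l}\equiv0\pmod e,\qquad
|V|\le Q^{1.5/K},\quad0<|V'|\le Q^{0.2/K}.
$$
Here $V'\ne0$ because the candidates are $\fl{\gamma n}$ apart. By
Lemma~\ref{lem:two} this congruence holds modulo $Q-\sigma$. So $Q-\sigma$
divides $V\pm V'q^s$ for some $s$ with $2n/K\le s\le n-0.8n/K$. But
$0<|V\pm V'q^s|<Q-1$, a contradiction. Thus each $j$ excludes fewer than $K$
candidates, and one candidate survives.

The principle applied to~\eqref{eq:many} gives $h$ such that $h-a$ is
negligible on $S_i$ for $i\not\equiv j-1,j$, and
$\|q^{r_j}(h-a)\|\ll Q^{-1.4/K}$. The last bound makes $h-a$ negligible on
$I_j$, $S_{j-1}$ and $S_j$ too. Negligibility is unaffected by moving an
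interval by $n$. Finally we translate all positions by $-t_0$, which is
allowed since $q\cH=\cH$.
\end{proof}

\begin{lemma}
\label{lem:carry}
In this setting, let $\theta$ be uniform on a coset of $\cH$, and let
$1\le V\le n^2$. The following hold with probability $1-o(1)$, uniformly in
$h\in\cA$.
\begin{itemize}
\item[(i)] If $h$ is negligible on $(s,t]$, then $\theta$ and $\theta+Vh$
have the same digits on $(s,t]$.
\item[(ii)] If $h$ is negligible on $S_{j-1}$ and $S_j$, then the words formed
by the digits of $\theta$ and of $\theta+Vh$ on $(t_{j-1}+l,t_j-l]$ are
congruent modulo $V$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $i$ we have $\|q^i\theta\|>Vq^{-l}$ with probability $1-o(1)$.
Taking $i=t$ gives (i). For (ii), call the interval $(s,t]$. The word formed
by the digits of $\theta$ there is $q^{t-s}\{q^s\theta\}-\{q^t\theta\}$. The
classes $q^sh$ and $q^th$ have real representatives $x,x'$ of size at most
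$q^{-l}$. So with probability $1-o(1)$ the word changes by
$V(q^{t-s}x-x')$, and $q^{t-s}x-x'$ is an integer.
\end{proof}

\subsection{Dwork's trace formula and its applications}

Let $\K$ be a finite extension of $\Q_p$, and let $U_0,\dots,U_{q-1}$ be
compact operators on a $\K$-Banach space with a countable orthonormal basis;
see~\cite{Ser}. For a word $w=i_1\cdots i_m$ put
$U_w=U_{i_1}\cdots U_{i_m}$. A {\it trace polynomial\/} is a function of $w$
which is a polynomial over $\K$ in finitely many expressions
$$
\Tr(U_wT_1U_wT_2\cdots U_wT_r),
$$
where the $T_i$ are fixed bounded operators.

\begin{lemma}
\label{lem:Dwork}
There are $\K$ and $U_0,\dots,U_{q-1}$, depending only on $E$, and trace
polynomials $\Psi_j$, depending only on $E$, $\sigma$ and $j\ge1$, such that
$$
\sum_i\alpha_i(\theta)^j~=~\Psi_j(w(\theta))
$$
for all $n$ and all $\theta\in\cA$ of order above $6$.
\end{lemma}

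\begin{proof}
Let $F(t,x,y)=0$ be a minimal Weierstrass equation over $\F_q[t]$, and let
$q^L=(\#\kk)^j$. Let $\chi$ be the composite of $\chi_\theta$ with the norm
from $\F_{q^L}$, and let $\psi$ be a nontrivial character of $\F_p$ composed
with the trace. Counting points on the fibers gives
$$
\sum_i\alpha_i(\theta)^j~=~q^{-2L}
\sum_{\substack{t,x,y,z\in\F_{q^L}\\ t\ne0}}\chi(t)\psi(zF(t,x,y)).
$$
Split this into eight sums of $\chi(x_1)\psi(f(\mathbf x))$ over tori
$\G_m^s$.

For each of them, Dwork's splitting function~\cite{Dw,AS} gives a power
series $H$, independent of $L$ and convergent on a closed polydisc of radius
greater than $1$, such that $\psi(f(\mathbf x))=\prod_{i<L}H(\mathbf x^{q^i})$
at Teichm\"uller points. On the Banach space of series convergent on that
polydisc, let $U_i'$ be multiplication by $x_1^iH$ followed by
$\sum c_{\mathbf u}\mathbf x^{\mathbf u}\mapsto
\sum c_{q\mathbf u}\mathbf x^{\mathbf u}$. These operators are compact. We have
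$\chi=\omega^{v}$, where $v$ is the word formed by the first $L$ digits of
$\theta$. By Dwork's trace formula the sum over the torus is therefore
$(q^L-1)^s\Tr U'_v$.

Expand $q^{-2L}(q^L-1)^s$, and absorb each power of $q^L$ by rescaling the
$U_i'$. The power sum becomes a fixed linear combination of traces
$\Tr U''_v$, for finitely many systems $U''$, with $v=w^j$ or
$v=(w\overline w)^j$. It remains to let $U_i$ be the direct sum of all the
$U''_i$ and $U''_{q-1-i}$, and to take for the $T_i$ the projections and
identifications among the summands.
\end{proof}

From now on we fix $c\ge1$ with $\|U_i\|\le q^c$ for all $i$.

\begin{lemma}
\label{lem:approx}
For each $b>0$ there is $D$ such that every word $z$ admits an approximation
$\|U_z-A_zB_z\|\le q^{-b|z|}$, where $A_zB_z$ factors through $\K^D$,
$\|A_z\|\le1$ and $\|B_z\|\le q^{c|z|}$.
\end{lemma}

\begin{proof}
By the Smith normal form and approximation by operators of finite rank, a
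compact operator $U$ has elementary divisors of sizes
$s_1\ge s_2\ge\cdots\to0$. They satisfy $\|\bigwedge^iU\|=s_1\cdots s_i$, and
$U$ is within $s_{D+1}$ of a product $AB$ through $\K^D$ with $\|A\|\le1$ and
$\|B\|\le\|U\|$. Choose $D$ so that
$\|\bigwedge^{D+1}U_i\|\le q^{-b(D+1)}$ for every digit $i$. Then
$s_{D+1}(U_z)\le\|\bigwedge^{D+1}U_z\|^{1/(D+1)}\le q^{-b|z|}$.
\end{proof}

The next statement is our main tool.

\begin{proposition}
\label{prop:transfer}
Let $\Phi$ be a trace polynomial and let $\beta,\eps,\eta>0$. There is $M$
such that the following holds for large $n$. Let $W$ be the $M$-smooth part
of $Q-\sigma$, let $\cH\subset W\cA$ be a subgroup of $\eps$-primitive order,
and let $\theta_0\in\cA$. Then the proportions of $\theta$ satisfying
\begin{equation}
\label{eq:small}
|\Phi(w(\theta))|_p~\le~Q^{-\beta}
\end{equation}
in $\theta_0+\cH$ and in $\theta_0+W\cA$ differ by at most $\eta$.
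\end{proposition}

A {\it definable family\/} consists of the subsets of some $\K^r$ given by a
single first-order formula in the language of valued fields, as its
parameters vary. We write $\|\cdot\|_{U^k(\cP)}$ for the Gowers norm on an
arithmetic progression $\cP$, identified with an interval.

\begin{proposition}
\label{prop:Gowers}
Fix a definable family $\cY$ of sets of $D\times D$ matrices, an integer
$K\ge2$, and numbers $b,\eta>0$ and $0<\lambda_0<1/10$. There is $M$ such that
the following holds for large $m$. Let $W\le m^2$ be prime to $p$, and let
$\cP$ be the set of words of length $m$ in a residue class modulo $W$. Let
$$
f(v)~=~1_Y(BU_vA),
$$
where $A$ and $B$ are maps from and to $\K^D$ of norm at most $q^{bm}$, and
$Y\in\cY$ is stable under translations of norm at most $q^{-bm}$. Then there
is $f^*:\cP\to[0,1]$ with $\|f-f^*\|_{U^K(\cP)}\le\eta$, such that $f^*(v)$
depends only on $v$ modulo $WM$ and on the first and last $\fl{\lambda_0m}$
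digits of $v$.
\end{proposition}

\subsection{Proof of Propositions~\ref{prop:transfer} and~\ref{prop:Gowers}}

We use two properties of definable families. They hold because $\Q_p$, in
which $\K$ can be defined by coordinates, is a distal structure~\cite{CGS}.
A set {\it crosses\/} $Y$ if it meets $Y$ without containing it.
\begin{itemize}
\item[(D1)] A definable family has finite Vapnik--Chervonenkis dimension.
Hence~\cite{Hau}, for $\tau>0$ and any finitely supported probability
measure, its indicator functions lie within $L^2$-distance $\tau$ of a set
of $O_\tau(1)$ functions.
\item[(D2)] (Cutting lemma, \cite[Theorem~3.2]{CGS}.) Given a definable family
and $\tau>0$, there are an integer $R$ and a second definable family with
the following property. For a set $Z$ chosen uniformly from any finite list
of members of the first family, the space is covered by $R$ members of the
second, each crossed by $Z$ with probability at most $\tau$. Repetitions in
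the list are allowed, as one sees by adding a dummy parameter.
\end{itemize}

We also use the following results of Green, Tao and Ziegler~\cite{GTZ}, in
their ultralimit form. Two bounded functions {\it correlate\/} if their
normalized inner product is not infinitesimal.
\begin{itemize}
\item[(N1)] A bounded function has non-infinitesimal $U^{k+1}$ norm if and only
if it correlates with a nilsequence of degree at most $k$. This may be taken
to be a component of a nilcharacter of degree $k$, and for $k=1$ a linear
phase. (For the ``if'' part see~\cite[Theorem~1.6.12]{Tao}.)
\item[(N2)] (\cite[Appendix~E, especially E.8 and E.11--E.13]{GTZ}.) Let
$k\ge2$. The symbols of nilcharacters of degree $k$ on an unbounded interval
form a torsion-free abelian group under tensor product, with inverse given
by conjugation. The symbol of $y\mapsto\boldsymbol\phi(a+by)$ does not depend
on $a$. It is multiplied by $r^k$ when $b$ is multiplied by a standard
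integer $r$. A nilcharacter with a component of non-infinitesimal mean has
symbol zero. A nilcharacter with symbol zero is a nilsequence of degree less
than $k$ on the interval.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:Gowers}]
Suppose the statement false, and take an ultraproduct of counterexamples with
$M=i!$ and $m\ge i$. It suffices to find an internal $f^*$ of the stated form
with $M$ standard. ``Almost every'' refers to Loeb measure.

For rational $0\le\lambda<\lambda_0$, a {\it $\lambda$-cell\/} is the set of
$v\in\cP$ with prescribed first and last $\fl{\lambda m}$ digits. It is a
progression with difference $Wq^{\fl{\lambda m}}$. Let $\lambda_1<\lambda_2<\cdots$
tend to $\lambda_0$. Let $f_i$ be the conditional expectation of $f$ given the
$\lambda_i$-cell and the class modulo $W\,i!$. These functions form a bounded
martingale. By countable saturation there is a bounded internal $f_\infty$
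such that the standard part of $\|f_i-f_\infty\|_2$ tends to $0$. Put
$g=f-f_\infty$. We prove the following by induction on $k\ge1$.
\begin{itemize}
\item[$(C_k)$] For each $\lambda$, on almost every $\lambda$-cell, $g$ has
infinitesimal $U^{k+1}$ norm.
\end{itemize}
The case $\lambda=0$, $k=K-1$ shows that $f^*=f_i$ works for large $i$. By the
construction of $f_\infty$, we already have:
\begin{itemize}
\item[$(C_0)$] For each $\lambda$, on almost every $\lambda$-cell, $g$
correlates with no function of standard period.
\end{itemize}

Assume that $(C_{k-1})$ holds and that $(C_k)$ fails for $\lambda$. By the
theorems of Fubini and Fatou, we can choose a $\lambda$-cell $\cC$ on which it
fails, such that $(C_{k-1})$ holds for the subcells of $\cC$ and a subsequence
of the $f_i$ tends to $f_\infty$ in $L^2(\cC)$. Identify $\cC$ with an interval.
By (N1), $g$ correlates on $\cC$ with a component $\phi$ of a nilcharacter
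$\boldsymbol\phi$ of degree $k$. So does $F=f-f_i$, for some $i$ with
$\lambda_i>\lambda$. Hence $F$ correlates with $\phi$ on some $\lambda_i$-cell
$\cC'\subset\cC$.

Fix $\mu>0$ with $\lambda_i+3\mu<\lambda_0$, and put $L=\fl{\mu m}$. For each
standard $j\ge0$, split the unprescribed digits of $v\in\cC'$ as
$$
x\,z\,y\,z'x',\qquad|x|=L-j,\quad|z|=|z'|=L,\quad|x'|=j.
$$
The length of $y$ does not depend on $j$. Write $y=y_0+Wy_1$ with
$0\le y_0<W$. Since $x$ is long, the triple $(z,z',y_0)$ is uniformly
distributed up to a factor $1+o(1)$. When everything else is fixed, $y_1$
runs over $[0,X)$ with $X=\fl{q^{|y|}/W}$, up to one value. As a function of
$y_1$, $\phi$ becomes
\begin{equation}
\label{eq:dilates}
\phi(a+q^{s+j}y_1),\qquad s=\fl{\lambda_im}-\fl{\lambda m}+L,
\end{equation}
for some $a$.

Fix $(z,z',y_0)$. Apply Lemma~\ref{lem:approx} to $z$ and $z'$, with a
standard exponent so large that $BU_vA$ changes by at most $q^{-bm}$. Then
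$$
f(v)~=~1_Y\bigl(C\cdot B_zU_yA_{z'}\cdot C'\bigr),
$$
where all three matrices have standard size and only $C,C'$ depend on
$j,x,x'$. The sets $\{\Gamma:C\Gamma C'\in Y\}$ form a definable family. Also,
$f_i$ has period $i!$ in $y_1$. So by (D1), for each $\tau>0$, the functions
$y_1\mapsto F(v)$ lie within $\tau$ of a set of $O_\tau(1)$ bounded functions,
as $j,x,x'$ vary.

Suppose that no two functions~\eqref{eq:dilates} with different $j$
correlate. For each $j<T$ choose $x,x'$ to maximize
$|\E_{y_1}F\overline\phi|$. By Bessel's inequality, the average of these $T$
maxima is at most $\tau+O_\tau(T^{-1/2})+o(1)$. Averaging over $(z,z',y_0)$
gives the same bound for $|\E_{\cC'}F\overline\phi|$. This is absurd for
small $\tau$ and large $T$. Thus two of the functions~\eqref{eq:dilates}, with
indices $j\ne j'$, do correlate.

Take a rational $\lambda'$ between $\lambda_i+3\mu$ and $\lambda_0$. Each
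$\lambda'$-cell in $\cC$ is a subprogression of some
$\{a+q^sy_1:0\le y_1<X\}$, and $y_1$ varies on it by only $o(X)$.

If $k\ge2$, then (N2) shows that $q^{jk}-q^{j'k}$ annihilates the symbol of
$\boldsymbol\phi(q^sy_1)$ on $[0,X)$. This symbol is therefore zero, and $\phi$
is a nilsequence of degree less than $k$ on every $\lambda'$-cell in $\cC$.

If $k=1$, let $\alpha$ be the frequency of $\phi$. We have
$\|(q^j-q^{j'})q^s\alpha\|\ll1/X$. So on every $\lambda'$-cell in $\cC$, $\phi$
is within $o(1)$ of a function of standard period.

In both cases $(C_{k-1})$ shows that $g$ does not correlate with $\phi$ on
almost every such cell. Hence it does not correlate with $\phi$ on $\cC$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
We prove the result with $5\eta$ in place of $\eta$. The integer $M$ is chosen
in Step~3, and the constants in Steps~1 and~2 do not depend on it. For fixed
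$M$ we have $W\ll n$, by lifting the exponent.

\medskip\noindent{\it Step 1: finite matrices.}
With the notation of Lemma~\ref{lem:blocks}, write
$$
w~=~u_0v_1u_1\cdots v_Ku_K,
$$
where $v_j$ occupies the positions $(t_{j-1}+l,t_j-l]$. Then $|u_j|\ge l$ and
$n/2K\le|v_j|\le n/2$. Apply Lemma~\ref{lem:approx} to the $u_j$ with a large
exponent $b$, and put
$$
\Gamma_j~=~B_{u_{j-1}}U_{v_j}A_{u_j},\qquad\|\Gamma_j\|\le Q^c.
$$
Replacing $U_w$ by $A_{u_0}\Gamma_1\cdots\Gamma_KB_{u_K}$ changes $\Phi(w)$ by at
most $Q^{O(1)}q^{-bl}\le Q^{-\beta}$. The new value is a polynomial of bounded
degree in the entries of the $\Gamma_j$, with coefficients of size $Q^{O(1)}$
depending on $u_0,u_K$. So~\eqref{eq:small} is equivalent to
$(\Gamma_1,\dots,\Gamma_K)\in Z$, where $Z=Z(u_0,u_K)$ belongs to a fixed
definable family. We include the conditions $\|\Gamma_j\|\le Q^c$ in the
definition of $Z$. Then $Z$ is stable under translations of norm at most
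$Q^{-b'}$, for a constant $b'$. We call sets with this property {\it thick}.

\medskip\noindent{\it Step 2: coloring the blocks.}
Let $w$ be uniform in the residue class modulo $W$ which corresponds to
$\theta_0+W\cA$ by~\eqref{eq:word}. Let $r_j$ be the class of $v_j$ modulo $W$.
Given $(u_{j-1},u_j,r_j)$, the block $v_j$ is independent of all other digits.

For $j=1,\dots,K$ in turn, we cover the space of matrices by a bounded number
$R$ of thick sets from a fixed definable family. The covering depends only on
$(u_{j-1},u_j,r_j)$. Let $Y_j$ be its first member containing $\Gamma_j$, and
call the index $c_j$ of this member the color of block $j$. We arrange that,
with probability at least $1-j\eta/K$, the set $Z$ does not cross
$$
Y_1\times\dots\times Y_j\times\{\Gamma_{j+1}\}\times\dots\times\{\Gamma_K\}.
$$
To pass from $j-1$ to $j$, let $Z^1$ be the set of $\Gamma$ for which
$$
Y_1\times\dots\times Y_{j-1}\times\{\Gamma\}\times\{\Gamma_{j+1}\}
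\times\dots\times\{\Gamma_K\}
$$
is contained in $Z$, and $Z^0$ the set for which it is disjoint from $Z$.
These sets are thick and lie in a fixed definable family. Given
$(u_{j-1},u_j,r_j)$, they are independent of $v_j$. Apply (D2), with
$\tau=\eta/2K$, to the average of their conditional distributions. Then $Y_j$
is crossed by neither of them with probability at least $1-\eta/K$, which is
what we need. Replacing each member of the covering by its
$Q^{-b'}$-neighborhood makes it thick and creates no new crossings.

Let $F^1(w)$ and $F^0(w)$ be the indicators that $Y_1\times\dots\times Y_K$ is
contained in $Z$, or disjoint from $Z$. The indicator of~\eqref{eq:small} lies
between $F^1$ and $1-F^0$ for {\it every\/} word, and $F^0+F^1$ has mean at
least $1-\eta-o(1)$ on $\theta_0+W\cA$. So it suffices to show, for $F=F^0$
and $F=F^1$, that the means of $F$ on any two cosets of $\cH$ in
$\theta_0+W\cA$ differ by at most $3\eta$. We have
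\begin{equation}
\label{eq:F}
F~=~\sum_{c_1,\dots,c_K\le R}\Theta_{c_1,\dots,c_K}\prod_{j=1}^Kf_{j,c_j}.
\end{equation}
Here $\Theta_{c_1,\dots,c_K}\in\{0,1\}$ depends only on the $u_i$ and $r_i$, and
$f_{j,i}(u_{j-1},v_j,u_j)$ is the indicator that block $j$ has color $i$.

\medskip\noindent{\it Step 3: removing the uniform parts.}
For fixed $(u_{j-1},u_j,r_j)$, Proposition~\ref{prop:Gowers} applies to
$f_{j,i}$, with $D$, $\cY$ and $b$ independent of $n$ and $W$. Applying it with
accuracy $\eta_1$, we obtain $M$ and functions $f^*_{j,i}$. Let $F^*$ be the
result of substituting these in~\eqref{eq:F}. We claim that if $\eta_1$ is
small enough, the means of $F$ and $F^*$ on each of our cosets of $\cH$ differ
by at most $\eta$.

We replace one factor at a time. We must then bound the mean of
$g\prod_kb_k$, where $g=f_{j,i}-f^*_{j,i}$ and $k$ runs over the $K$ elements of
$\{0,\dots,K\}\setminus\{j\}$. Here $|b_k|\le1$, the function $b_0$ depends only
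on the $u_i$ and $r_i$, and for $k\ge1$ the function $b_k$ depends only on
$(u_{k-1},v_k,u_k)$.

Let $m=|v_j|$ and let $\xi>0$ be small. For integers $0\le y<\xi q^m/W$ put
$$
a(y)~=~yq^{n-t_j+l}/(Q-\sigma).
$$
By~\eqref{eq:word}, adding $Wa(y)$ to $\theta$ adds $Wy$ to $v_j$ and changes
nothing else in $w$, except with probability $O(\xi)+o(1)$. By
Lemma~\ref{lem:blocks}, choose $h\in\cH$ with $h-a(y)$ negligible on $I_j$ and
$I_k$, or on $I_j$ and all the $S_i$ if $k=0$. Put $h_k(y)=Wh$. By
Lemma~\ref{lem:carry}, except with probability $O(\xi)+o(1)$, adding $h_k(y)$ to
$\theta$ adds $Wy$ to $v_j$ and preserves $u_{j-1}$, $u_j$ and the value of $b_k$.

The mean is unchanged when $\theta$ is replaced by $\theta+\sum_kh_k(y_k)$.
Averaging over the $y_k$, we see that it equals
$$
\E_\theta\,\E_{(y_k)}\ g\Bigl(u_{j-1},v_j+W\sum_ky_k,u_j\Bigr)
\prod_kb_k\Bigl(\theta+\sum_{k'\ne k}h_{k'}(y_{k'})\Bigr)+O(\xi)+o(1),
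$$
where $g$ is extended by zero. The factor with index $k$ does not involve
$y_k$. Embed the variables in a cyclic group of order about $2^Kq^m/W$, and
absorb the restriction on each $y_k$ in a factor with a different index. Then
$K$ applications of the Cauchy--Schwarz inequality bound the inner mean by
$O_\xi(\|g\|_{U^K})=O_\xi(\eta_1)$. Choosing first $\xi$ and then $\eta_1$ proves
the claim. These choices do not depend on $W$.

\medskip\noindent{\it Step 4: the structured part.}
The bounded function $F^*$ depends only on the digits in the $S_i$ and on the
$v_j$ modulo $WM$. The order of $W\cA$ is prime to $M$, so each $a\in W\cA$
can be written as $WMa'$. Choose $h\in\cH$ with $a'-h$ negligible on all the
$S_i$. By Lemma~\ref{lem:carry},
$$
F^*(\theta+a-WMh)~=~F^*(\theta)
$$
for all but a proportion $o(1)$ of $\theta\in\theta_0+\cH$. So the means of $F^*$
on $\theta_0+\cH$ and on $\theta_0+a+\cH$ differ by $o(1)$. With Step~3, this
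completes the proof.
\end{proof}

\subsection{Characters of nearly maximal order}

Here $p\ge5$. Let $\mathcal V$ be the middle extension to $\G_m$ of the
$\ell$-adic sheaf $H^1(E)$. The perverse sheaf $\cM=\mathcal V(1)[1]$ is
geometrically irreducible and pure of weight $0$. The group $G$ is its
geometric Tannakian group for multiplicative convolution~\cite{Katz}.

For $v=0,\infty$, let $o_v\in\{1,2,3,4,6\}$ be the least ramification degree
over which $E$ becomes semistable at $v$.

\begin{lemma}
\label{lem:large}
Suppose that $o_0\ne o_\infty$, that at least one of the fibers at $0$ and
$\infty$ has type other than ${\rm I}_0$ and ${\rm I}_0^*$, and that no map
$t\mapsto ct$ with $c\ne1$ preserves the set of bad points in
$\overline\F_q^\times$. Then $G={\rm GL}_N$.
\end{lemma}

\begin{proof}
Twisting by a Kummer sheaf does not change $G$. After a suitable twist, the
unipotent part of the local monodromy is a single Jordan block at one of
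$0,\infty$ and is zero at the other. By~\cite[Theorem~17.1]{Katz}, a pure
geometrically irreducible object with this property, which is isomorphic to
none of its nontrivial multiplicative translates, has $G={\rm GL}_N$.
\end{proof}

For~\eqref{eq:example} with $d=1$, the fibers at $0$ and $\infty$ have types
${\rm I}_1$ and ${\rm IV}^*$, and the discriminant is
$t(1-431t-864t^2-432t^3)$. It is squarefree for $p\ne109$. So the lemma applies,
with $N=3$.

\begin{lemma}
\label{lem:Katz}
Suppose that $E$ has large monodromy, and fix $J\ge1$. Let $\cH\subset\cA$ have
index at most $Q^{1/3}$. For all but a proportion $o(1)$ of the $\theta$ in any
coset of $\cH$, exactly $\delta$ of the $\alpha_i(\theta)$ satisfy $\alpha^J=1$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be an irreducible representation of ${\rm GL}_N$, and let
$s_\Lambda(\theta)$ be its character evaluated at the $\alpha_i(\theta)$. By
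\cite[Chapters~1--7]{Katz}, there is a perverse sheaf $\Lambda(\cM)$ over $\F_q$,
pure of weight $0$, such that
\begin{equation}
\label{eq:Mellin}
s_\Lambda(\theta)~=~\sum_{x\in\kk^\times}\chi_\theta(x)
\Tr({\rm Frob}_{\kk,x}\mid\Lambda(\cM))
\end{equation}
when $\theta$ has order above $6$. Since $G\supset{\rm SL}_N$, it is geometrically
irreducible. Either it is punctual, and then $\Lambda$ is a character of finite
order on $G$, or it is $\cG[1]$ for a middle extension sheaf $\cG$ of weight $-1$
which is not a Kummer sheaf. By Deligne's theorem the right side
of~\eqref{eq:Mellin} is always bounded, so we may ignore the $\theta$ of small
order. Averaging over a coset of $\cH$ restricts $x$ to the annihilator of $\cH$.

Let $\sigma=1$. The annihilator has at most $Q^{1/3}$ elements, so
$\E s_\Lambda\ll Q^{-1/6}$ unless $\Lambda(\cM)$ is punctual. Every limiting
distribution on ${\rm U}(N)$ is therefore invariant under translation by
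${\rm SU}(N)$, and is Haar measure if $N=1$. The closed set where some eigenvalue
satisfies $\alpha^J=1$ thus has measure zero, as required.

Let $\sigma=-1$, and let $\Lambda$ be a Schur functor. We claim that
\begin{equation}
\label{eq:moments}
\E s_\Lambda~=~1+O(Q^{-1/6}).
\end{equation}
By the Koszul sign rule, the Weil pairing is a symmetric Verdier self-duality
of $\cM$. External product and direct image give a symmetric self-duality of
each convolution power of $\cM$, invariant under the symmetric group. As the
representations of that group are orthogonal, $\Lambda(\cM)$ is symmetrically
self-dual over $\F_q$. If it is punctual, it is supported at a point of
$\F_q^\times$, where Frobenius acts by $\pm1$. Then $s_\Lambda=1$, since
$\kk=\F_{Q^2}$ and every $\chi_\theta$ is trivial on $\F_Q^\times$.

Otherwise $\cG$ has an alternating pairing with values in
$\overline\Q_\ell(1)$. The annihilator of $\cH$ consists of at most $Q^{1/3}$
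cosets $\tau\F_Q^\times$. The trivial coset contributes
$$
\sum_{x\in\F_Q^\times}\Bigl(\Tr({\rm Frob}_{\F_Q,x}\mid{\textstyle\bigwedge^2}\cG)
-\Tr({\rm Frob}_{\F_Q,x}\mid{\rm Sym}^2\cG)\Bigr)~=~1+O(Q^{-1/2}).
$$
On any other coset we sum, over $\F_Q^\times$, the trace function of the tensor
induction of $[\tau]^*\cG$. This has weight $-2$ and bounded conductor, and
geometrically it is $[\tau]^*\cG\otimes[\tau^Q]^*\cG$. The sum is $O(Q^{-1/2})$
unless $\cG$ is geometrically isomorphic to its translate by
$\tau^{Q-1}\ne1$. Such an isomorphism would give a nontrivial character of $G$
inside $\Lambda\otimes\Lambda^\vee$, contrary to Schur's lemma for ${\rm SL}_N$.
This proves~\eqref{eq:moments}.

Now let $g$ be Haar distributed in ${\rm U}(N)$. Schur orthogonality gives
$$
\E\Tr\Lambda(g\overline g)~=~\sum_{i,j}\E\,\Lambda(g)_{ij}
\overline{\Lambda(g)_{ji}}~=~1.
$$
The characteristic polynomial of $g\overline g$ is real. So is
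$\prod(X-\alpha_i(\theta))$, because $-\theta=Q\theta$. By~\eqref{eq:moments} and the
method of moments, the latter converges in distribution to the former. Having
more than $\delta$ eigenvalues with $\alpha^J=1$ is a closed real analytic
condition on $g\overline g$. It fails for general $g\in{\rm SO}(N)$, so it has
probability zero.

Finally, $\prod\alpha_i(\theta)=\pm1$, and~\eqref{eq:moments} for $\Lambda=\det$
shows that the sign is almost always $+1$. If $N$ is odd, this forces some
$\alpha_i(\theta)$ to equal $1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Vanishing}}

By Lemma~\ref{lem:Dwork}, each $\alpha_i(\theta)$ lies in one of the finitely many
extensions of $\K$ of degree at most $N$. So the roots of unity among them have
bounded order. It is therefore enough to fix $J\ge1$ and to prove both
assertions for
$$
\rho_J(e)~=~\#\{i:\alpha_i(\theta)^J=1\},\qquad\theta\text{ of order }e.
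$$

For $0\le r\le N$, let $\Phi_r(\theta)$ be the coefficient of $X^r$ in
$\prod_i(X+1-\alpha_i(\theta)^J)$. Then $\rho_J(e)$ is the least $r$ with
$\Phi_r(\theta)\ne0$. By Lemma~\ref{lem:Dwork} and Newton's identities, $\Phi_r$ is
a trace polynomial in $w(\theta)$. Put $\beta=12JN$, and let $\pi_r(e)$ be the
proportion of the $\theta$ of order $e$ with $|\Phi_r(\theta)|_p\le Q^{-\beta}$.

As $\theta$ runs over the elements of order $e$, the numbers
$Q^{2JN}\Phi_r(\theta)$ run over the conjugates of an integer of $\Q(\mu_e)$.
Their complex absolute values are at most $Q^{3JN}$. If they are nonzero, their
product is a nonzero rational integer, and so has $p$-adic absolute value at
least $Q^{-3JN\varphi(e)}$. Hence
\begin{equation}
\label{eq:gap}
\pi_r(e)=1\ \text{ if }\Phi_r(\theta)=0,\qquad
\pi_r(e)\le1/4\ \text{ otherwise.}
\end{equation}

Apply Proposition~\ref{prop:transfer} to $\Phi_r$, with $\eps/2$ in place of
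$\eps$ and with $\eta=1/5$. This gives $M$ and $W$. For an $\eps$-primitive $e$,
let $\cH$ be the subgroup of order
$$
e'~=~e\Big/\gcd\Bigl(e,\ W\prod_{\ell\le n/\log n}\ell\Bigr),
$$
where $\ell$ runs over primes. We have $\cH\subset W\cA$. By Chebyshev's bound
$e/e'=Q^{o(1)}$, so $e'$ is $\eps/2$-primitive.

If $\theta_0$ has order $e$, the proportion of elements of $\theta_0+\cH$ whose
order is not $e$ is at most
\begin{equation}
\label{eq:generators}
\sum_{\ell\mid e,\ \ell>n/\log n}\frac1\ell~\le~
\sum_{n/\log n<\ell\le n}\frac1\ell+O\Bigl(\frac1{\log n}\Bigr)~=~o(1).
\end{equation}
Average the uniform measure on $\theta_0+\cH$ over all $\theta_0$ of order $e$. By
symmetry and~\eqref{eq:generators}, the result is within $o(1)$ of the uniform
measure on the elements of order $e$.

The class of $\theta_0$ in $\cA/W\cA$ is uniform among the classes whose order is
the $M$-smooth part of $e$. By Proposition~\ref{prop:transfer}, $\pi_r(e)$ is
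therefore within $1/5+o(1)$ of a quantity that depends on $e$ only through this
part. By~\eqref{eq:gap}, the $M$-smooth part determines whether $\Phi_r$ vanishes.
Taking the largest $M$ that arises proves (i).

For (ii), let $W$ correspond to this final $M$, and put
$$
e^*~=~\gcd(e,W)\,(Q-\sigma)/W.
$$
This is a multiple of $e$, so it is $\eps$-primitive, and it has the same
$M$-smooth part. Thus $\rho_J(e)=\rho_J(e^*)$. The subgroup $\cH$ attached as above
to $e^*$ has index $Q^{o(1)}$ in $\cA$. By~\eqref{eq:generators} and
Lemma~\ref{lem:Katz}, some $\theta$ of order $e^*$ has exactly $\delta$ eigenvalues
with $\alpha^J=1$. So $\rho_J(e)=\delta$, and the theorem is proved.

\section{Proof of Theorem~\ref{thm:Rank}}

By Lemma~\ref{lem:primitive} and the divisor bound, the divisors of $d$ which are
not $\eps$-primitive have sum $O(Q^{1/P+2\eps})$. The others satisfy
$\rho(e)=\overline\rho(e)=\delta$ by Theorem~\ref{thm:Vanishing}, and have
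$\ell_q(e)=2n$ if $\sigma=-1$. Since $\sum_{e\mid d}\varphi(e)=d$ and $\eps$ is
arbitrary, \eqref{eq:an} gives the formula for $R^{\rm an}(d)$,
and~\eqref{eq:Tate} gives the upper bounds for $R(d)$ and $\overline R(d)$. It
remains to produce points when $\delta=1$.

We use Qiu's Gross--Zagier formula~\cite[Section~1.2]{Qiu}. Together with the
theorem of Tunnell and Saito, it has the following consequence. Let $F'/F$ be a
separable quadratic extension of global function fields, and let $\chi$ be a
character of a cyclic extension of $F'$ which is dihedral over $F$. Suppose that
$E/F$ has multiplicative reduction at a place which is inert in $F'$ and at which
$\chi$ is unramified. If $L(E/F',\chi,s)$ has a simple zero at $s=1$, then $\chi$
occurs in the complexified Mordell--Weil group of $E$ over that cyclic extension.

Take $F=\F_Q(t)$ and $F'=\F_{Q^2}(t)$, and let $e$ be an $\eps$-primitive divisor
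of $d$. The field $F'(t^{1/e})$ is dihedral over $F$, because
$Q\equiv-1\pmod e$. Since $N$ is odd and $p\ge5$, $E$ has multiplicative reduction
at a place of $F$ of odd degree other than $0$ and $\infty$. This place is inert in
$F'$ and unramified in $F'(t^{1/e})$. As $\rho(e)=1$, every character of $\mu_d$ of
order $e$ occurs in $E(\F_{Q^2}(t^{1/d}))\otimes\mathbb C$.

The group ${\rm Gal}(\F_{Q^2}/\F_q)$, of order $2n$, permutes these $\varphi(e)$
eigenspaces freely. Each orbit therefore contributes an invariant vector. Summing
over the $\eps$-primitive divisors $e$ of $d$, we obtain
\begin{equation}
\label{eq:lower}
R(d)~\ge~\sum_e\frac{\varphi(e)}{2n},\qquad
\overline R(d)~\ge~\sum_e\varphi(e).
\end{equation}
This completes the proof.

\begin{proof}[Proof of Corollary~\ref{cor:Average}]
Let $n=3\cdot5\cdot7\cdots$ be the largest product of initial odd primes with
$Q+1\le x$. By the prime number theorem, its number of divisors is
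$$
T~=~(\log x)^{(\log2+o(1))/\log\log\log x}.
$$
By Zsigmondy's theorem, $Q+1$ has at least $T-1$ distinct prime factors. Hence it
has at least $2^{T-2}$ divisors $e>Q^{1/2}$. These are $1/7$-primitive by
Lemma~\ref{lem:primitive}, since $P\ge3$. For every $d$ we have
$R(d)\ge R(\gcd(d,Q+1))$, so~\eqref{eq:lower} gives
$$
\sum_{d\le x}R(d)~\ge~\sum_e\Bigl\lfloor\frac xe\Bigr\rfloor\frac{\varphi(e)}{2n}
~\gg~\frac{2^Tx}{n\log n}.
$$
Since $n\ll\log x$ and $\log2>1/2$, the result follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Adolphson and S. Sperber, Twisted exponential sums and Newton
polyhedra, {\it J. Reine Angew. Math.} {\bf 443} (1993), 151--177.

\bibitem{Ber} L. Berger, Towers of surfaces dominated by products of curves and
elliptic curves of large rank over function fields, {\it J. Number Theory}
{\bf 128} (2008), 3013--3030.

\bibitem{Bru} A. Brumer, The average rank of elliptic curves I,
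{\it Invent. Math.} {\bf 109} (1992), 445--472.

\bibitem{BKM} J. Byszewski, J. Konieczny and C. M\"uller, Gowers norms for
automatic sequences, {\it Discrete Anal.} (2023), Paper No.~4.

\bibitem{Cas} J. W. S. Cassels, {\it An introduction to the geometry of numbers},
Springer, 1959.

\bibitem{Cyc} Central nonvanishing of Dirichlet twists and stabilization in
cyclotomic towers, preprint, arXiv:2612.41574.

\bibitem{CGS} A. Chernikov, D. Galvin and S. Starchenko, Cutting lemma and
Zarankiewicz's problem in distal structures, {\it Selecta Math.} {\bf 26} (2020);
arXiv:1612.00908.

\bibitem{Chi} G. Chinta, Analytic ranks of elliptic curves over cyclotomic fields,
{\it J. Reine Angew. Math.} {\bf 544} (2002), 13--24.

\bibitem{CHU} R. Concei\c c\~ao, C. Hall and D. Ulmer, Explicit points on the
Legendre curve II, {\it Math. Res. Lett.} {\bf 21} (2014), 261--280.

\bibitem{Dar} H. Darmon, Heegner points and elliptic curves of large rank over
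function fields, in {\it Heegner points and Rankin $L$-series}, MSRI Publ.
{\bf 49}, Cambridge Univ. Press, 2004, 317--322.

\bibitem{DK} A. Dasgupta and R. Khan, Upper bounds for analytic ranks of elliptic
curves over cyclotomic fields, {\it Int. Math. Res. Not.} (2025), no.~11, rnaf137.

\bibitem{Dw} B. Dwork, On the rationality of the zeta function of an algebraic
variety, {\it Amer. J. Math.} {\bf 82} (1960), 631--648.

\bibitem{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of
multiplicative functions and applications, {\it J. Amer. Math. Soc.} {\bf 30}
(2017), 67--157.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers
$U^{s+1}[N]$-norm, {\it Ann. of Math.} {\bf 176} (2012), 1231--1372.

\bibitem{Hau} D. Haussler, Sphere packing numbers for subsets of the Boolean
$n$-cube with bounded Vapnik--Chervonenkis dimension, {\it J. Combin. Theory
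Ser.~A} {\bf 69} (1995), 217--232.

\bibitem{Katz} N. M. Katz, {\it Convolution and equidistribution: Sato--Tate
theorems for finite-field Mellin transforms}, Ann. of Math. Studies {\bf 180},
Princeton Univ. Press, 2012.

\bibitem{PS} C. Pomerance and I. E. Shparlinski, Rank statistics for a family of
elliptic curves over a function field, {\it Pure Appl. Math. Q.} {\bf 6} (2010),
21--40.

\bibitem{Qiu} C. Qiu, The Gross--Zagier--Zhang formula over function fields,
{\it Math. Ann.} {\bf 384} (2022); arXiv:1903.02092.

\bibitem{Roh} D. E. Rohrlich, On $L$-functions of elliptic curves and cyclotomic
towers, {\it Invent. Math.} {\bf 75} (1984), 409--423.

\bibitem{Ser} J.-P. Serre, Endomorphismes compl\`etement continus des espaces de
Banach $p$-adiques, {\it Publ. Math. IH\'ES} {\bf 12} (1962), 69--85.

\bibitem{Spi} L. Spiegelhofer, The level of distribution of the Thue--Morse
sequence, {\it Compos. Math.} {\bf 156} (2020), 2560--2587.

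\bibitem{Tao} T. Tao, {\it Higher order Fourier analysis}, Amer. Math. Soc., 2012.

\bibitem{Tate} J. Tate, On the conjectures of Birch and Swinnerton-Dyer and a
geometric analog, {\it S\'eminaire Bourbaki}, Exp.~306, 1966.

\bibitem{Ulm} D. Ulmer, Elliptic curves with large rank over function fields,
{\it Ann. of Math.} {\bf 155} (2002), 295--315.

\bibitem{Ulm2} D. Ulmer, $L$-functions with large analytic rank and abelian
varieties with large algebraic rank over function fields, {\it Invent. Math.}
{\bf 167} (2007), 379--408.

\end{thebibliography}

\end{document}
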